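\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Kbar}{\overline K}
\newcommand{\Gbar}{\overline G}
\newcommand{\hh}{\widehat h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bff}{\mathbf f}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bn}{\mathbf n}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\ddb}{i\partial\bar\partial}
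\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gen}{gen}

\begin{document}

\title[Iterated Galois groups in higher dimension]{Iterated Galois groups of
endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex curve, and let $f$ be a
non-isotrivial endomorphism of $\P^N$ of degree $d$ over $K$, where $N,d\ge2$
and $(N,d)\ne(2,2)$. Suppose that $f$ lies outside a certain proper closed
subset of the space of endomorphisms. We show that the Galois group of the tree
of preimages of a point $\beta$ has full Hausdorff dimension in the iterated
monodromy group of $f$ if and only if $\beta$ is not periodic, postcritical, or
symmetric. We also show that all but an exponentially small proportion of the
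$n$th preimages of any non-postcritical point are stable, and that the Galois
action on the tree determines an iterate of $f$ up to conjugacy. The main tool
is a Roth-$abc$ estimate, with a power saving, in every dimension.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{intro}

Let $K=\C(B)$, where $B$ is a smooth projective curve. (Function fields over
$\overline\Q$ are included, since extending the constants changes none of the
Galois groups below.) Let $f:\P^N\to\P^N$ be a morphism over $K$ given by forms
of degree $d\ge2$, and put $D=d^N$. For $\beta\in\P^N(\Kbar)$ write
\[
K_n(f,\beta)=K(f^{-n}(\beta)),\qquad G_n(f,\beta)=\Gal(K_n(f,\beta)/K(\beta)).
\]
Taking for $\beta$ the generic point of $\P^N_K$, or of $\P^N_{\Kbar}$, gives
the arithmetic and geometric monodromy groups $G_n(f)\supseteq\Gbar_n(f)$ of
$f^n$. They act on the $D$-ary rooted tree $T_n$ of height $n$. We use the
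subscript $\infty$ for inverse limits. The point $\beta$ is \emph{postcritical}
if it lies on $f^n(\Crit f)$ for some $n\ge1$, where $\Crit f$ is the critical
hypersurface. If it is not, then $G_\infty(f,\beta)$ is a subgroup of
$G_\infty(f)$, well defined up to conjugacy.

By analogy with Serre's theorem on elliptic curves \cite{Serre}, this subgroup
should be large unless $\beta$ is special; see \cite{Jones} for a survey. For
$N=1$, Bridy, Doyle, Ghioca, Hsia and Tucker \cite{BDGHT} proved that it has
finite index when $f=x^q+c$ is non-isotrivial, $q$ is a prime power, and $\beta$
is neither periodic nor postcritical. Cubic polynomials are treated in
\cite{BT}. The authors of \cite{BDGHT} went on to pose the problem in arbitrary
dimension \cite{Question}. The earlier results known to us in that setting
concern commutative algebraic groups (see \cite{JR}) or products of unicritical
polynomials \cite{Question}. The one-dimensional method applies an $abc$
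inequality to the forward orbit of a critical point. When $N\ge2$, that orbit is
replaced by a sequence of hypersurfaces of exponentially growing degree, and an
inequality for points with respect to a fixed divisor no longer applies
directly.

In this paper we treat general endomorphisms of $\P^N$, and \emph{we assume
$N\ge2$ throughout}. We measure $G_\infty(f,\beta)$ by the number
\[
\dim(f,\beta)=\liminf_{n\to\infty}\frac{\log|G_n(f,\beta)|}{\log|G_n(f)|},
\]
which is its Hausdorff dimension in $G_\infty(f)$ when $\beta$ is not
postcritical \cite{BS}. In a compact $\ell$-adic Lie group, the closed subgroups
of Hausdorff dimension $1$ are exactly the open ones.

We need some terminology. The height $h(V)$ of a hypersurface is the height of
the coefficient vector of its equation, and its canonical height is
$\hh_f(V)=\lim D^{-n}h(f^n_*V)$. We call $f$ \emph{critically active} if every
irreducible component of $\Crit f$ over $\Kbar$ has positive canonical height.
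We call $f$ \emph{admissible} if it is critically active, $D\ge5$, and
$\Gbar_2(f)=\Aut(T_2)$. Two pairs $(f_1,\beta_1)$ and $(f_2,\beta_2)$ are
\emph{related} by $\sigma\in\PGL_{N+1}(\Kbar)$ if
$\sigma f_1^\ell=f_2^\ell\sigma$ for some $\ell\ge1$ and $\sigma$ sends a point
of $\bigcup_{n\ge0}f_1^{-n}(\beta_1)$ to a point of
$\bigcup_{n\ge0}f_2^{-n}(\beta_2)$. The point $\beta$ is \emph{symmetric} if
$(f,\beta)$ is related to itself by some $\sigma\ne1$. Finally, $\beta$ is
\emph{stable} if $G_n(f,\beta)$ is transitive on $f^{-n}(\beta)$ for all $n$,
and \emph{eventually stable} \cite{JL} if the number of orbits is bounded.

\begin{thm}\label{main}
Let $f$ be admissible and let $\beta\in\P^N(K)$. The following are equivalent:
\begin{enumerate}
\item The point $\beta$ is not periodic, postcritical, or symmetric.
\item We have $\dim(f,\beta)=1$.
\end{enumerate}
If these conditions hold and $\beta$ is eventually stable, then the odd part of
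the index $[\Aut(T_n):G_n(f,\beta)]$ is bounded as $n\to\infty$.
\end{thm}

The hypothesis on $f$ holds for every family through a general point.

\begin{prop}\label{general}
Suppose that $(N,d)\ne(2,2)$. The complex variety of degree $d$ endomorphisms of
$\P^N$ has a dense Zariski open subset $U$ such that every non-isotrivial
$f\in U(K)$ is admissible.
\end{prop}

\begin{rem}
Y.~Zhang \cite{YZ} has shown that a general endomorphism has trivial iterated
centralizer. For such a map no point is symmetric, and the exceptions in
Theorem~\ref{main} are exactly those found in \cite{BDGHT}.
\end{rem}

The proof of Theorem~\ref{main} passes through a stability theorem, which needs
no assumption on the monodromy. Here and below, $\theta\in(0,1/N)$ is a constant
depending only on $N$.

\begin{thm}\label{stable}
Let $f$ be critically active, and suppose that $\beta\in\P^N(K)$ is not
postcritical. Then all but at most $CD^{(1-\theta)n}$ of the $D^n$ points of
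$f^{-n}(\beta)$ are stable, where $C$ depends only on $K$, $f$, and an upper
bound for $h(\beta)$. In particular, $\beta$ is stable as soon as
$G_n(f,\beta)$ is transitive for one $n$ with $D^{\theta n}>C$.
\end{thm}

We also obtain an analog of Faltings's isogeny theorem, together with a
disjointness theorem. For polynomials in one variable over number fields, Peng
and Tucker \cite{PT} derive a statement like (a) from the $abc$ and Vojta
conjectures.

\begin{thm}\label{disjoint}
Let $f_1,f_2$ be admissible endomorphisms of $\P^N$ of degree $d$, and suppose
that $\beta_i\in\P^N(K)$ is not postcritical for $f_i$.
\begin{enumerate}
\item[(a)] Suppose that there is an isomorphism between the two trees of
preimages that commutes with an open subgroup of $\Gal(\Kbar/K)$. Then there are
$\sigma\in\PGL_{N+1}(\Kbar)$ and $\ell\ge1$ with
$\sigma f_1^\ell=f_2^\ell\sigma$ and $\sigma(\beta_1)=\beta_2$.
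\item[(b)] Suppose that neither $\beta_i$ is periodic or symmetric, and that the
two pairs are not related. Then
$\log[K_n(f_1,\beta_1)\cap K_n(f_2,\beta_2):K]=o(D^n)$.
\end{enumerate}
\end{thm}

For comparison, in (b) each $\log[K_n(f_i,\beta_i):K]$ is asymptotic to a
positive multiple of $D^n$. All of these results rest on the following theorem.
It plays the role of the Roth-$abc$ estimate in \cite{BDGHT}, and it holds for
every endomorphism.

\begin{thm}\label{roth}
Let $V\subset\P^N_K$ be a geometrically irreducible hypersurface with
$\hh_f(V)>0$, and let $S\subset B$ be a finite set containing the places of bad
reduction of $f$. Suppose that $\beta\in\P^N(K)$ is not postcritical and lies on
no $f^n(V)$, $n\ge0$. Then the closures of $f^{-n}(\beta)$ and $V$ in
$(B\setminus S)\times\P^N$ meet transversally in
\[
\hh_f(V)D^n+O(D^{(1-\theta)n})
\]
points, and their total intersection number satisfies the same estimate. The
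implied constant depends on $\beta$ only through an upper bound for $h(\beta)$.
\end{thm}

The closest earlier result is due to Ji and Xie \cite{JX}, who show that in a
bifurcating family the ratio of genus to degree tends to infinity along every
generic sequence of preimage curves.

To prove Theorem~\ref{roth} we intersect $V$ with the $n$th preimage of a
general line through $\beta$. This gives algebraic points of unbounded degree on
a curve, and for these points Vojta's $(1+\epsilon)$-inequality is nearly an
equality. There is then very little room for tangencies. Siu's inequality
converts transversality into a Hilbert irreducibility theorem along backward
orbits (Proposition~\ref{hilbert}), and the rest is Galois theory.

\begin{rem}
We do not prove that the index of $G_\infty(f,\beta)$ is finite, and the finite
index question of \cite{Question} remains open. Two things are missing: control
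of the sparse exceptional set in Theorem~\ref{stable}, and control of the last
powers of $2$ in the index. A further hypothesis would also be needed. If a
non-postcritical point $\beta$ lies on a proper periodic subvariety, then the
preimages on that subvariety form Galois orbits of size $o(D^n)$, and the index
is infinite. Theorems~\ref{main} and~\ref{stable} apply to such points as well.
\end{rem}

\section{Wreath products}\label{wreath}

In this section $D\ge5$. The results are elementary; see \cite{KNR} for related
uses of nonabelian composition factors in the study of iterates.

A subgroup of $S_D^m$ has at most $m$ composition factors isomorphic to $A_D$,
with equality if and only if it contains $A_D^m$. Hence a subgroup $G$ of
$\Aut(T_n)$ has at most $1+D+\dots+D^{n-1}$ such factors. We call $G$
\emph{large} if equality holds. Equivalently, for each $i<n$ the image of $G$ in
$\Aut(T_{i+1})$ contains $A_D^{D^i}$. A large group is transitive on each level,
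and its other composition factors have order $2$.

Write $G^\perf$ for the last term of the derived series. If $G$ is large, then
so is $G^\perf$, and $H^\perf=G^\perf$ for every large normal subgroup $H$ of
$G$.

\begin{lem}\label{product}
Let $G\le\Aut(T_n)^s$ have large projections $G_1,\dots,G_s$, and suppose that
the image of $G$ in $\Aut(T_1)^s$ contains $A_D^s$. Then
$G\supseteq\prod G_i^\perf$.
\end{lem}

\begin{proof}
Replacing $G$ by $G^\perf$, we may assume that each $G_i$ is perfect. The
nonabelian chief factors of $G_i$ are the groups $A_D^{D^j}$ with $0\le j<n$,
and only one of these is simple. So $G_i$ has a unique maximal normal subgroup,
namely the kernel of its action on $T_1$. By induction on $s$, the group $G$
maps onto $\prod_{i<s}G_i$. If $G$ were not the full product, Goursat's lemma
would identify a simple quotient of $G_s$ with one of $\prod_{i<s}G_i$, and so
with one of some $G_i$, $i<s$. This contradicts the hypothesis on the first
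level.
\end{proof}

\begin{lem}\label{local}
Let $G\le\Aut(T_n)$ with $n\ge2$. Suppose that the stabilizer of each vertex of
level at most $n-2$ induces all of $\Aut(T_2)$ on the two levels above that
vertex. Then $G$ is large.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=2$ being clear. The stabilizer of a vertex
of level $1$ induces a large group on the tree above it. Let $H$ be the kernel
of $G\to S_D$. The image of $H$ in that large group is normal, of index at most
$(D-1)!<|A_D|$, so it is large too. Lemma~\ref{product} applies to $H$, and
counting composition factors finishes the proof.
\end{proof}

\begin{lem}\label{signs}
If $G\le\Aut(T_n)$ is large, then $[G:G^\perf]\le2^{(D-2)^n}$.
\end{lem}

\begin{proof}
Let $Q$ be a Sylow $3$-subgroup of $G^\perf$. Its image in $\Aut(T_{i+1})$
contains a Sylow $3$-subgroup of $A_D^{D^i}$, and hence a $3$-cycle on each set
of siblings. So $Q$ has at most $(D-2)^i$ orbits on level $i$.

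Take the subgroup of the image of $G$ in $\Aut(T_{i+1})$ that acts trivially on
$T_i$, and let $M\subseteq\mathbb F_2^{D^i}$ be its quotient by $A_D^{D^i}$. The
corresponding module for $G^\perf$ contains $[M,Q]$. Since $|Q|$ is odd, we have
$M=[M,Q]\oplus M^Q$, and $\dim M^Q\le(D-2)^i$. Now multiply over $i<n$.
\end{proof}

\section{Necessary conditions}

Residue field extensions in a Galois cover have degree at most the order of the
group. Therefore
\begin{equation}\label{special}
|G_n(f,\gamma)|\le|G_n(f)|\qquad\text{for all }\gamma\in\P^N(\Kbar).
\end{equation}
We also have $|G_{n+k}(f)|\le|\Aut(T_n)|\,|G_k(f)|^{D^n}$ and
$\log|\Aut(T_n)|\le D^n\log D!$. Letting $n$ and then $k$ tend to infinity shows
that
\[
\kappa(f)=\lim_{n\to\infty}D^{-n}\log|G_n(f)|
\]
exists; for $N=1$ compare \cite{LP}. If $f$ is admissible, then every
$\Gbar_n(f)$ is large by Lemma~\ref{local}, because a preimage of the generic
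point is again generic. In particular $\kappa(f)>0$.

\begin{lem}\label{bezout}
A hypersurface $Z$ contains at most $d^{-n}D^n\deg Z$ points of
$f^{-n}(\beta)$.
\end{lem}

\begin{proof}
For a general line $\Lambda$ through $\beta$, the set $Z\cap f^{-n}(\Lambda)$ is
finite. Apply B\'ezout's theorem.
\end{proof}

\begin{prop}\label{necessary}
If $f$ is admissible and $\beta\in\P^N(K)$ is periodic, postcritical, or
symmetric, then $\dim(f,\beta)<1$.
\end{prop}

\begin{proof}
We will find an integer $m$, a finite extension $L/K$, and a set
$A\subseteq f^{-m}(\beta)$ with $|A|<D^m$, such that
$K_{m+n}(f,\beta)\subseteq L(f^{-n}(A))$ for infinitely many $n$. By
\eqref{special} and $\kappa(f)>0$, this gives $\dim(f,\beta)\le1-D^{-m}$.

If $\beta$ is postcritical, take $A=f^{-m}(\beta)$ with $m$ large. If
$f^m(\beta)=\beta$, take $A=f^{-m}(\beta)\setminus\{\beta\}$. Then
$K_{m+n}(f,\beta)$ is generated by $f^{-n}(A)$ and $K_n(f,\beta)$, and the
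inclusion follows by induction for all multiples $n$ of $m$.

Finally, suppose that $\beta$ is symmetric and not postcritical. Let
$\sigma\ne1$ commute with $f^\ell$ and send $\gamma\in f^{-m}(\beta)$ to a point
of $f^{-m'}(\beta)$. We may assume $m\ge m'$. The equation
$f^{m-m'}(x)=\sigma(x)$ defines a proper closed set. By Lemma~\ref{bezout}, we
may assume that $\gamma$ lies outside it, after replacing $\gamma$ by a preimage
under a power of $f^\ell$. Put $A=f^{-m}(\beta)\setminus\{\gamma\}$. Then $A$
contains $f^{-(m-m')}(\sigma\gamma)$, and
$f^{-n}(\gamma)=\sigma^{-1}f^{-n}(\sigma\gamma)$ whenever $\ell\mid n$. So any
field of definition of $\sigma$ will serve as $L$.
\end{proof}

\section{Height Estimates}\label{heights}

Let $L/K$ be finite. Its places $w$ are the points of a curve covering $B$, and
$e_w$ denotes the ramification index. For a vector or a polynomial, $\ord_w$ is
the least order of a coefficient, and we say \emph{primitive at $w$} when it is
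zero. A point $x\in\P^N(L)$ with coordinates $\bx$ has height
$h(x)=-[L:K]^{-1}\sum_w\ord_w\bx$.

Let $V=\{F=0\}$ be a hypersurface over $K$. For $x\notin V$ and $L=K(x)$, put
\[
\lambda_w=\ord_wF(\bx)-\ord_wF-\deg F\cdot\ord_w\bx\ge0,
\]
\[
I_S(V,x)=\frac1{[L:K]}\sum_{w\nmid S}\lambda_w,\qquad
I^1_S(V,x)=\frac{\#\{w\nmid S:\lambda_w=1\}}{[L:K]}.
\]
The product formula gives
\begin{equation}\label{liouville}
I^1_S(V,x)\le I_S(V,x)\le h(V)+h(x)\deg V.
\end{equation}

Let $\bff$ be a homogeneous lift of $f$ that is primitive at $v\in B$, and let
$\rho_v$ be the order of its resultant. Then $\sum_v\rho_v=(N+1)Dh(f)$, and for
$w\mid v$ we have
\begin{equation}\label{res}
0\le\ord_w\bff(\bx)-d\ord_w\bx\le e_w\rho_v.
\end{equation}
Thus $d^{-n}h(f^n(x))=\hh_f(x)+O(d^{-n})$, where $\hh_f(x)$ is the canonical
height. From now on, $S$ contains all $v$ with $\rho_v>0$, for each map under
consideration.

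We use the standard intersection-theoretic form of this estimate; see
\cite{Zhang}. Let $X=(\P^N)^s$ and $r=sN$, and let $\Phi=(f_1,\dots,f_s)$, where
each $f_i$ has degree $d$. Let $Y$ be smooth, projective and geometrically
irreducible, and let $\pi:Y\to X_K$ be generically finite of degree $m$. We work
on normal projective models of $Y$ over $B$, all isomorphic away from $S$, and
we pull divisors back freely. Write $\cF$ for a fiber and $\cF_S$ for the sum of
the fibers over $S$. Let $H$ be the class of $\mathcal O(1,\dots,1)$ on $X_\C$,
and let $L_k$ be $d^{-k}$ times its pullback under $\Phi^k\pi$. Then $L_k$ is
nef, $L_k^{r+1}=0$, and $L_k^r\cF=mH^r$.

For $k'\ge k$, the resultant bound shows that $L_{k'}-L_k$ is $\Q$-linearly
equivalent to a divisor lying between $\pm Cd^{-k}\cF_S$. It follows that
\begin{equation}\label{tate}
|(L_{k'}^r-L_k^r)A|\le C'd^{-k}\,L_0^{r-1}A\cF
\end{equation}
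whenever $A$ is a nef divisor or a horizontal prime divisor. When $Y=X=\P^N$,
the intersection of $L_k^N$ with the closure of $V$ is $D^{-k}h(f^k_*V)$. Hence
\begin{equation}\label{canonical}
D^{-k}h(f^k_*V)=\hh_f(V)+O(d^{-k}\deg V),
\end{equation}
with a constant depending only on $N$, $d$ and $h(f)$. Note that
$\deg f^k_*V=d^{-k}D^k\deg V$. In particular, preperiodic hypersurfaces have
canonical height zero. Also $\hh_f(f_*V)=D\hh_f(V)$.

\begin{lem}\label{run}
Let $\alpha\notin V$ and $\gamma=f^k(\alpha)$, where $k\ge0$. If
$[K(\alpha):K(\gamma)]=D^k$, then
\[
I^1_S(V,\alpha)\le\hh_f(V)+Cd^{-k}(1+h(\gamma)),
\]
where $C$ depends only on $f$ and $V$.
\end{lem}

\begin{proof}
The map $f^k$ is finite and flat over $B\setminus S$, so the projection formula
gives
\begin{equation}\label{projection}
\sum_{\alpha'\in f^{-k}(\gamma)}I_S(V,\alpha')=I_S(f^k_*V,\gamma).
\end{equation}
The $D^k$ terms on the left are equal. Apply \eqref{liouville} and
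\eqref{canonical}.
\end{proof}

The next lemma says that a small point which lifts to a cover ramified over $V$
loses a definite share of its simple intersections with $V$. The method is the
one used to prove equidistribution in \cite{Yuan,Gubler}.

\begin{lem}\label{siu}
Let $V\subset\P^N_K$ be a geometrically irreducible hypersurface, and let
$V'\subset X$ be its preimage under the first projection. Let $m_1$ be the total
degree over $V'$ of the components of $\pi^*V'$ of multiplicity one. Suppose
that $S$ is large enough. Then for each $\epsilon>0$ there are $\tau>0$ and a
proper closed set $Z\subset X$ such that
\[
I^1_S(V,\alpha_1)\le\frac{m_1}m\,\hh_{f_1}(V)+\epsilon
\]
whenever $(\alpha_1,\dots,\alpha_s)\in\pi(Y(K(\alpha_1)))$ lies outside $Z$ and
$\sum\hh_{f_i}(\alpha_i)\le\tau$.
\end{lem}

\begin{proof}
Fix a smooth model on which $\pi$ extends to a morphism to $B\times X_\C$. We
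require that the pullback of the closure of $V'$ have no vertical component away
from $S$. Let $\cE$ be the closure of the sum of the components of $\pi^*V'$ of
multiplicity one.

For a large integer $T$, let $\mathcal G_T$ be the exceptional Cartier divisor
of the blowup of the scheme $\cE\cap T\cF_S$, and put $\cE_T=\cE-\mathcal G_T$.
This divisor is effective and agrees with $\cE$ away from $S$. Choose $A$ such
that $A$ and $A-\cE$ are base point free. Then $\cE_T=A'-A''$, where
\[
A'=A+T\cF_S-\mathcal G_T,\qquad A''=A+T\cF_S-\cE
\]
are base point free, with generic fibers independent of $T$. By \eqref{tate}, we
have $(L_{k'}^r-L_k^r)\cE_T=O(d^{-k})$ uniformly in $T$ and $k'\ge k$.

If $T$ is large in terms of $k$, the pushforward of $\cE_T$ to a fixed model
carrying $L_k$ has no vertical component. The projection formula then gives
$L_k^r\cE_T=m_1H^rD^{-k}h((f_1^k)_*V)$. Choose a rational number $c$ with
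$0<c-(m_1/m)\hh_{f_1}(V)<\epsilon/2$. We can now fix $k$, $T$ and $\delta>0$ so
that
\[
L_{k'}^r(c\cF-\cE_T)\ge\delta\qquad\text{for all }k'\ge k.
\]
Put $M=uL_{k'}+A''+c\cF$, where $u$ is a positive integer. As $L_{k'}^{r+1}=0$,
we get
\[
M^{r+1}-(r+1)M^rA'\ge(r+1)\delta u^r-O(u^{r-1}),
\]
uniformly in $k'$. Fix $u$ making this positive. By Siu's inequality
\cite[Theorem 2.2.15]{Laz}, the divisor $M-A'=uL_{k'}+c\cF-\cE_T$ is big, so
some multiple of it is effective.

Let $y\in Y(K(\alpha_1))$ lie over $(\alpha_1,\dots,\alpha_s)$ and outside both
this effective divisor and $\pi^{-1}(V')$. At each place counted by
$I^1_S(V,\alpha_1)$, the curve defined by $y$ meets $\cE$. Taking degrees on
this curve gives
\[
I^1_S(V,\alpha_1)\le c+u\Big(\sum\hh_{f_i}(\alpha_i)+O(d^{-k'})\Big).
\]
It remains to take $k'$ large and $\tau$ small.
\end{proof}

\section{A curvature estimate}\label{curvature}

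We need a form of Vojta's $(1+\epsilon)$-inequality, which is a theorem of
Yamanoi \cite{Yamanoi} and of McQuillan, with absolute constants. A curvature
proof of that inequality has recently been given in \cite{Curv}. We include a
proof of the precise statement that we use. It relies on Bers fiber spaces
\cite{Bers} and on horizontal lifts as in \cite{Schumacher}.

We normalize a hyperbolic metric $e^\varphi|dz|^2$ by
$\varphi_{z\bar z}=e^\varphi$. The form $\omega=e^\varphi\,i\,dz\wedge d\bar z$
then has total mass $2\pi$ times the absolute value of the Euler characteristic.

Let $\Sigma\subset B$ be finite, with $\chi_B=2\gen(B)-2+|\Sigma|>0$. Let
$\cD\subset(B\setminus\Sigma)\times\P^1$ be a curve that is finite \'etale over
$B\setminus\Sigma$ and contains the constant sections $0,1,\infty$. Let $\cU$ be
its complement, and let $e^{\varphi(t,z)}|dz|^2$ be the hyperbolic metric of the
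fiber $\cU_t$.

\begin{prop}\label{vojta}
Let $t:\Gamma\to B$ be a branched cover of degree $e$, and let $g$ be a rational
function on $\Gamma$. Let $\Pi\subset\Gamma$ be a finite set such that $(t,g)$
maps $\Gamma\setminus\Pi$ into $\cU$, and put
$\chi_\Gamma=2\gen(\Gamma)-2+|\Pi|$. Suppose that
\begin{equation}\label{growth}
e^{\varphi(t,g)/2}\ge|\zeta|^{-m_w+o(1)}\qquad(\zeta\to0)
\end{equation}
in a local coordinate $\zeta$ at each $w\in\Pi$. Then for $0<\epsilon\le1$,
\[
\sum_{w\in\Pi}m_w\le(1+\epsilon)\chi_\Gamma+C\epsilon^{-1}e\chi_B,
\]
where $C$ is an absolute constant.
\end{prop}

We first prove two lemmas. All constants in this section are absolute.

\begin{lem}\label{chart}
The function $\varphi$ is smooth. Given a point of $\cU$, there is a fiber
preserving holomorphic covering $\{(t,z):t\in\bD,\ z\in\Omega_t\}\to\cU$ that
lies over the universal covering $\bD\to B\setminus\Sigma$ and sends $(0,0)$ to
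the given point, with the following properties. Each $\Omega_t$ lies in
$\{|z|\le2\}$. In the new coordinates, $\varphi$ and its derivatives of order at
most $4$ are $O(1)$ at the origin.
\end{lem}

\begin{proof}
Over $\bD$, the curve $\cD$ is a holomorphic motion of a finite set. By
\cite{Slod} it extends to a holomorphic motion $H_t$ of the sphere, whose
Beltrami coefficient is holomorphic in $t$ and has norm at most $|t|$. Let
$p:\bD\to\cU_0$ be a universal covering sending $0$ to the given point, and let
$\mu_t$ be the pullback of this coefficient by $p$.

Let $w_t(z)=z+O(1/z)$ solve the Beltrami equation with coefficient $\mu_t$ in
$\bD$ and $0$ outside, and put $\Omega_t=w_t(\bD)$. Since $w_t$ is univalent
outside the disc, $\Omega_t\subset\{|z|\le2\}$. The maps $H_tpw_t^{-1}$ form the
required covering, as in \cite{Bers}.

Let $W_{t,t'}$ be the solution fixing $0,1,\infty$ whose coefficient is $\mu_t$
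in $\bD$ and the reflection of $\mu_{\overline{t'}}$ outside. It depends
holomorphically on $(t,t')$, so $\Psi(t,t',z)=W_{t,t'}(w_t^{-1}(z))$ is
holomorphic. By compactness of normalized quasiconformal maps, there is an
absolute $r_0>0$ such that $\Psi$ is defined and $|\Psi-z|<1/100$ for
$|t|,|t'|<r_0$ and $|z|<1/2$. By symmetry, $\Psi(t,\bar t,\cdot)$ maps
$\Omega_t$ conformally onto $\bD$. So $e^\varphi=2|\Psi_z|^2(1-|\Psi|^2)^{-2}$
at $t'=\bar t$, and the Cauchy estimates finish the proof.
\end{proof}

\begin{lem}\label{stokes}
Let $v$ be smooth on $\Gamma$ outside finitely many points $w$, and suppose that
$v\le(m_w+o(1))\log|\zeta|^2$ at each of them. If $\ddb v\ge\Theta$ away from
these points, where $\Theta$ is integrable, then $\int\Theta+2\pi\sum m_w\le0$.
\end{lem}

\begin{proof}
Let $\nu_w(s)$ be the mean of $v$ on the circle $\log|\zeta|^2=s$ around $w$. By
Stokes's theorem, the integral of $\ddb v$ outside such circles is
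$-2\pi\sum\nu_w'(s_w)$. The growth condition gives
$\limsup_{s\to-\infty}\nu'_w(s)\ge m_w$, and the $s_w$ may be chosen
independently.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vojta}]
Let $\omega_B=e^\psi\,i\,dt\wedge d\bar t$ and $\omega_\Gamma$ be the hyperbolic
forms of $B\setminus\Sigma$ and $\Gamma\setminus\Pi$. Put
$\xi=-e^{-\varphi}\varphi_{t\bar z}$. On $\cU$ we have
\[
\ddb\varphi=e^\varphi\,i\,(dz-\xi\,dt)\wedge\overline{(dz-\xi\,dt)}
+(\varphi_{t\bar t}-e^\varphi|\xi|^2)\,i\,dt\wedge d\bar t.
\]
A fiber preserving change of coordinates alters $\varphi$ by a pluriharmonic
function, so both summands are intrinsic. Write the pullback of the first
summand to $\Gamma$ as $R\,\omega_B$. Where $t$ is a local coordinate,
$R=e^{\varphi-\psi}|g'-\xi|^2$. Lemma~\ref{chart} gives
\begin{equation}\label{first}
\ddb\varphi(t,g)\le(R+C)\omega_B,\qquad(1+R)\omega_B\le C\omega_\Gamma.
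\end{equation}
For the second inequality, lift the universal covering of $\Gamma\setminus\Pi$
to the bounded domain of that lemma and apply the Cauchy estimate at the origin.

We claim that for $M\ge1$, away from the ramification points of $t$,
\begin{equation}\label{bochner}
\ddb\log(M+R)\ge\big((1-C/M)R-CM\big)\omega_B.
\end{equation}
Work at the origin of the coordinates of Lemma~\ref{chart}. Put
$q(t)=\varphi(t,g(t))-\psi(t)$ and $u=(g'-\xi)\exp(q(0)/2+q_t(0)t)$. Since $g$
is holomorphic, at $t=0$ we have
\[
|u|^2=R,\quad|u_{\bar t}|^2+|u_{t\bar t}|\le C(1+R),\quad
q_{t\bar t}\ge e^\psi(R-C),
\]
\[
|R_t|^2\le R(|u_t|+|u_{\bar t}|)^2,\quad
R_{t\bar t}=|u_t|^2+|u_{\bar t}|^2+2\operatorname{Re}(\bar uu_{t\bar t})
+Rq_{t\bar t}.
\]
Therefore
\begin{align*}
\partial_t\partial_{\bar t}\log(M+R)
&\ge\frac{M|u_t|^2-2R|u_t||u_{\bar t}|}{(M+R)^2}-C\sqrt R
+\frac{e^\psi R(R-C)}{M+R}\\
&\ge-\frac{|u_{\bar t}|^2}M-C\sqrt R+e^\psi(R-M-C).
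\end{align*}
Since $e^{\psi(0)}=2$ and $\sqrt R\le R/M+M$, this proves \eqref{bochner}.

By \eqref{first}, the function $v=\log((M+R)\omega_B/\omega_\Gamma)$ is bounded
above and $R\,\omega_B$ is integrable. Moreover
$\ddb v=\ddb\log(M+R)+\omega_B-\omega_\Gamma$. Lemma~\ref{stokes}, with all
exponents equal to zero, gives
\[
(1-C/M)\int R\,\omega_B\le2\pi\chi_\Gamma+2\pi CMe\chi_B.
\]
The same lemma applied to $-\varphi(t,g)$ gives
$2\pi\sum m_w\le\int(R+C)\omega_B$. Now take $M$ to be a large constant times
$1/\epsilon$.
\end{proof}

\section{The Roth-\texorpdfstring{$abc$}{abc} estimate}

\begin{proof}[Proof of Theorem~\ref{roth}]
By \eqref{projection}, \eqref{liouville} and \eqref{canonical}, the total
intersection number is at most $\hh_f(V)D^n+O(d^{-n}D^n)$. So we need only find
enough transversal intersections, and we may enlarge $S$ and take $n$ large.

After permuting the coordinates and conjugating by a translation, we may assume
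that $\beta=[1:0:\dots:0]$. This adds at most $h(\beta)$ places to $S$, and it
changes the height of a form by at most its degree times $O(h(\beta))$. Implied
constants below depend only on $N$, $d$, $\deg V$, $\hh_f(V)$, $\gen(B)$, and
bounds for $h(f)$, $h(V)$ and $|S|$. The letter $c$ denotes a sufficiently large
constant depending only on $N$, and we put $j=\lfloor n/(2c+3)\rfloor$.

\smallskip\noindent\emph{Step 1: a general line.}
Let $\bP=(P_0,\dots,P_N)$ and $\bQ=(Q_0,\dots,Q_N)$ be lifts of $f^j$ and $f^n$,
and let $J=\det d\bP$. Choose constant coordinates $y_0,\dots,y_N$ such that the
hyperplanes $y_a=0$ and $y_a=y_b$ ($a\ne b$) avoid $f^{-j}(\beta)$. Let $W$ be
the pushforward by $f^j$ of the sum of these hyperplanes and $\{J=0\}$. Then
$\beta\notin W$, and by \eqref{canonical} the degree and height of $W$ are
$\ll d^{cj}$. The irreducible hypersurface $f^n(V)$ has height $\gg d^n$,
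because $\hh_f(V)>0$. So it is not a component of $W$.

Let $\cV$ be the closure of $V$ in $(B\setminus S)\times\P^N$, and define
$\phi:\cV\to\P^N_\C$ by $\phi(t,x)=f_t^n(x)$. Since $\beta\notin f^n(V)$, the
fiber $\phi^{-1}(\beta)$ is finite, and $\beta$ lies on the reduction of
$f^n_*V$ at only finitely many places. By these remarks and Bertini's theorem, a
general constant line $\Lambda$ through $\beta$ has the following properties.
\begin{enumerate}
\item[(a)] The curve $f^{-j}(\Lambda)$ is smooth. The intersection
$\Xi=V\cap f^{-n}(\Lambda)$ is transversal, and $f^n(\Xi)$ avoids $W$.
\item[(b)] No reduction of $f^n_*V$ contains $\Lambda$.
\item[(c)] If $p\in\phi^{-1}(\beta)$ is a smooth point of $\cV$ and the image of
$d\phi_p$ contains the direction of $\Lambda$, then $\phi$ is \'etale at $p$.
\end{enumerate}
After a constant change of coordinates fixing $\beta$, we may assume that
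$\Lambda=\{x_2=\dots=x_N=0\}$, and that the coordinate $z=x_1/x_0$ omits
$0,1,\infty$ on $f^n(\Xi)$. The points $f^n(x)$, $x\in\Xi$, are the zeros on
$\Lambda$ of the equation of $f^n_*V$. So (b) and Gauss's lemma give
\begin{equation}\label{total}
\sum_{x\in\Xi}h(f^n(x))=h(f^n_*V),\qquad|\Xi|=d^{-n}D^n\deg V.
\end{equation}

Let $\cD=\{0,1,\infty\}\cup(W\cap\Lambda)$. Let $\Sigma$ consist of $S$, the
places where $\beta$ reduces into $W$, and the places above which two points of
$\cD$ have the same reduction. Add three more places to ensure $\chi_B>0$. The
number of points of $\cD$ and the sum of their heights are bounded by
$3+\deg W$ and $h(W)$. Hence $|\Sigma|\ll d^{cj}$. The closure of $\cD$ is
\'etale over $B\setminus\Sigma$, and we define $\cU$ and $\varphi$ as in
Section~\ref{curvature}.

Fix $x\in\Xi$. Let $\Gamma$ be the curve with function field $K(x)$, and put
\[
e=[K(x):K],\qquad y=f^{n-j}(x),\qquad g=z(f^n(x)).
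\]
Then $\deg g=e\,h(f^n(x))$, and
\begin{equation}\label{small}
e\,h(x)\le d^{-n}\deg g+O(e),\qquad e\,h(y)\le d^{-j}\deg g+O(e).
\end{equation}

\smallskip\noindent\emph{Step 2: the genus of $\Gamma$.}
We show that
\begin{equation}\label{genus}
2\gen(\Gamma)-2\le(N-1)\deg g+O(d^{-n}\deg g+ne).
\end{equation}
Let $F$ be an equation of $V$. By (a) and Euler's identity, the matrix with rows
$dF,dQ_2,\dots,dQ_N$ at $\bx$ has kernel spanned by $\bx$. So its vector of
signed maximal minors is $\Delta\bx$ for some $\Delta\ne0$. The integer
\[
\delta_w=\ord_w\Delta-\ord_wF-(\deg F-N-1)\ord_w\bx-(N-1)\ord_w\bQ(\bx)
\]
is unchanged by scaling $F$, $\bQ$ or $\bx$. By the product formula and
\eqref{small},
\[
\sum_w\delta_w=(N-1)\deg g+O(d^{-n}\deg g+e).
\]
For $w\mid v$, inequality \eqref{res} gives
$\ord_wd\bff(\mathbf a)\ge\ord_w\bff(\mathbf a)-\ord_w\mathbf a-e_w\rho_v$ for
every nonzero vector $\mathbf a$. By the chain rule,
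$\delta_w\ge-(N-1)ne_w\rho_v$. Thus \eqref{genus} will follow from the
Riemann--Hurwitz formula once we show that $\delta_w\ge e_w-1$ for $w\nmid S$.

Write the completed local rings as $\C[[t]]\subset\C[[\zeta]]$ with
$t=\zeta^{e_w}$. In a suitable affine chart, $x$ is the value at $Z=\zeta$ of a
vector $x(Z)\in\C[[t]][Z]^N$. It solves $N$ equations $E_i$ with coefficients in
$\C[[t]]$, whose Jacobian at $x$ has order $\delta_w$. Write
$E_i(X)=\sum_ka_{ik}(X)(X_k-x_k)$ with $a_{ik}\in\C[[\zeta]][X]$. For each
$e_w$th root of unity $\mu\ne1$, the point $x(\mu\zeta)$ is a solution different
from $x$, since $x$ generates the extension. So the polynomial
$\det(a_{ik}(x(Z)))$ is divisible by $\prod_{\mu\ne1}(Z-\mu\zeta)$. Its value at
$Z=\zeta$ is the Jacobian, which is therefore divisible by $\zeta^{e_w-1}$.

\smallskip\noindent\emph{Step 3: the derivative of an inverse branch.}
The map $f^j$ is \'etale at $y$. Let $\partial y$ be the tangent vector at $y$
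that it sends to $\partial/\partial z$. Near $w\in\Gamma$, the Fubini--Study
length of $\partial y$ is comparable to $|\zeta|^{-r_w}$ for an integer $r_w$.

Represent $\partial y$ by a vector $\mathbf v$ with
$d\bP(\mathbf v)=P_0\mathbf e_1$. By Euler's identity, $d\bP$ sends
$\by\wedge\mathbf v$ to $d^jP_0^2\,\mathbf e_0\wedge\mathbf e_1$. So, up to the
order and signs of its entries, $\by\wedge\mathbf v=d^jP_0^2\bn/J$, where $\bn$
is the vector of maximal minors of $(dP_2,\dots,dP_N)$. In this step, orders at
$w$ are computed after scaling $\bP$ and $\by$ to be primitive at $w$. Then
\[
r_w=\ord_wJ(\by)-2\ord_wP_0(\by)-\ord_w\bn(\by).
\]
Put $a_w=\max(\ord_wg,0)$ and $b_w=\min(\ord_wJ(\by),\ord_wP_1(\by))$. Then
$b_w\ge\min(r_w,a_w)$ and $b_w\ge0$.

The forms $J,P_1,\dots,P_N$ have no common zero, since $\beta$ is not
postcritical. By (a), the same is true of $P_2,\dots,P_N$ together with two
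general constant linear combinations of the entries of $\bn$. The two
corresponding resultants are nonzero. Each is a homogeneous polynomial over
$\C$, of degree $O(d^{Nj})$, in the coefficients of $\bP$, and
$h(\bP)\ll d^j$. Since $P_2,\dots,P_N$ vanish at $y$, the orders of these
resultants bound $b_w$ and $\ord_w\bn(\by)$. Hence
\begin{equation}\label{gcd}
\sum_wb_w+\sum_w\ord_w\bn(\by)\ll d^{cj}e.
\end{equation}
By the product formula,
\[
\sum_w\big(\ord_wJ(\by)-2\ord_wP_0(\by)\big)
=(N-1)e\big(d^jh(y)+h(\bP)\big)-(N+1)e\,h(y).
\]
As $\deg g\le e(d^jh(y)+h(\bP))$, we conclude from \eqref{small} and \eqref{gcd}
that
\begin{equation}\label{forced}
\sum_wr_w\ge(N-1)\deg g-O(d^{-j}\deg g+d^{cj}e).
\end{equation}
The main terms of \eqref{genus} and \eqref{forced} are equal, and they will
cancel in the next step.

\smallskip\noindent\emph{Step 4: the multiple zeros of $g$.}
Let $\Pi$ be the set of points of $\Gamma$ that $(t,g)$ does not map into $\cU$.
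By (a) it is finite, and $|\Pi|\ll d^{cj}(\deg g+e)$.

For $t\notin\Sigma$, every local inverse of $f_t^j$ along $\Lambda$ continues to
the universal cover of $\cU_t$, and its coordinate ratios $y_a/y_b$ omit
$0,1,\infty$. The hyperbolic metric of the thrice punctured sphere dominates a
multiple of the spherical metric. So the Schwarz lemma shows that
$e^{\varphi(t,g)/2}$ is at least a positive constant times the length of
$\partial y$. In particular, $r_w\le0$ and $a_w=0$ for $w\notin\Pi$. For
$w\in\Pi$, condition \eqref{growth} holds with the following exponents.
\begin{itemize}
\item If $a_w>0$, take $m_w=\max(r_w,a_w)$, so that $m_w\ge r_w+a_w-b_w$. This
is allowed because $\cU_t$ is itself contained in the thrice punctured sphere.
\item If $a_w=0$ and $w\mid\Sigma$, take $m_w=r_w$.
\item If $a_w=0$ and $w\nmid\Sigma$, take $m_w=r_w+1$. Indeed, $g$ meets exactly
one branch of $\cD$ at $w$. Comparing $\cU_t$ with a punctured disc and with a
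thrice punctured sphere shows that $e^{\varphi(t,g)/2}$ is comparable to
$|\zeta|^{-k}/\log(1/|\zeta|)$ for some integer $k$. The logarithm forces
$k>r_w$.
\end{itemize}
Adding these up, we obtain
\[
\sum_{w\in\Pi}(m_w-1)\ge\sum_w\big(r_w+\max(a_w-1,0)-b_w\big)-e|\Sigma|.
\]
By Proposition~\ref{vojta}, the left side is at most
$2\gen(\Gamma)-2+\epsilon\chi_\Gamma+O(\epsilon^{-1}d^{cj}e)$. Here
$\chi_\Gamma\ll d^{cj}(\deg g+ne)$. Take $\epsilon=d^{-(c+1)j}$ and use
\eqref{genus}, \eqref{gcd} and \eqref{forced}. The result is
\begin{equation}\label{multiple}
\sum_w\max(a_w-1,0)\ll d^{-j}\deg g+nd^{(2c+1)j}e.
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
The function $g$ has at least $\deg g-2\sum_w\max(a_w-1,0)$ simple zeros.
Discard those that lie over $S$ and those that map to singular points of $\cV$.
Some partial derivative of $F$ is nonzero at $x$, so by \eqref{small} we discard
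$O(d^{-n}\deg g+e)$ of them.

Each remaining zero maps to a point $p\in\phi^{-1}(\beta)$, and $\phi$ is
\'etale at $p$ by (c). Thus $F$ and $Q_1,\dots,Q_N$ give local coordinates on
$B\times\P^N$ at $p$. In other words, the closure of $f^{-n}(\beta)$ meets $\cV$
transversally there. Since $\phi^{-1}(\Lambda)$ is smooth at $p$, the point $p$
determines both the Galois orbit of $x$ and the zero of $g$.

Now sum over the Galois orbits in $\Xi$. By \eqref{total}, \eqref{canonical} and
\eqref{multiple}, the number of transversal intersections is at least
\[
\hh_f(V)D^n-O\big(D^n(d^{-j}+nd^{(2c+1)j-n})\big).
\]
This proves the theorem with $\theta=1/(N(2c+3))$.
\end{proof}

Each transversal intersection gives a place with $\lambda_w=1$. So under the
hypotheses of Theorem~\ref{roth} we have
\begin{equation}\label{average}
D^{-n}\sum_{\alpha\in f^{-n}(\beta)}I^1_S(V,\alpha)\ge\hh_f(V)-CD^{-\theta n}.
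\end{equation}

\section{Eventual Stability}\label{stability}

In this section $f$ is critically active and $\beta\in\P^N(K)$ is not
postcritical. Constants depend on $\beta$ only through a bound for its height,
except in Lemma~\ref{thick}.

By a \emph{ramified cover} we mean a finite surjective morphism
$\pi:Y\to\P^N_K$, with $Y$ normal and geometrically irreducible, whose branch
locus has a geometric component $V$ such that $\hh_f(V)>0$ and
$\beta\notin\bigcup_{n\ge0}f^n(V)$. A point $\alpha$ \emph{lifts} to $Y$ if
$\alpha\in\pi(Y(K(\alpha)))$.

The basic examples are as follows. After a finite extension of $K$ we have
$G_k(f)=\Gbar_k(f)$. Let $\mathcal C_k$ be the set of quotients of the Galois
closure of $f^k$ by the proper subgroups of this group. By purity of the branch
locus and the simple connectedness of $\P^N$, each of them is branched along a
hypersurface. This hypersurface is an iterated image of a critical component, so
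the members of $\mathcal C_k$ are ramified covers. If a point $\alpha$ of the
tree lifts to none of them, then $G_k(f,\alpha)=\Gbar_k(f)$.

\begin{prop}\label{hilbert}
Let $Y$ be a ramified cover. Then at most $CD^{(1-\theta)n}$ points of
$f^{-n}(\beta)$ lift to $Y$.
\end{prop}

\begin{proof}
We may replace $K$ by a finite extension. Let $Y_1,\dots,Y_s$ consist of $Y$ and
the members of $\mathcal C_1$. Let $V_i$ be the corresponding branch components,
which we assume to be defined over $K$, and put $\eta_i=\hh_f(V_i)$. Call a
point \emph{exceptional} if it lifts to some $Y_i$, and let $p_n$ be the
proportion of exceptional points in $f^{-n}(\beta)$.

For $\alpha\in f^{-n}(\beta)$, let $k(\alpha)\le n$ be the largest $k$ such that
none of $f(\alpha),\dots,f^k(\alpha)$ is exceptional. Then
$[K(\alpha):K(f^k(\alpha))]=D^k$ for $k=k(\alpha)$, so Lemma~\ref{run} gives
\[
I^1_S(V_i,\alpha)\le\eta_i+Cd^{-k(\alpha)}.
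\]
For $k<n$, the proportion of $\alpha$ with $k(\alpha)=k$ is at most $p_{n-1-k}$.

Next apply Lemma~\ref{siu} to the identity map and to resolutions of the $Y_i$.
For the latter we have $m_1<m$. So there is $c_0>0$ with the following property.
For each small $\epsilon>0$, all large $n$, and all $\alpha\in f^{-n}(\beta)$
outside a proper closed set $Z_\epsilon$,
\[
I^1_S(V_i,\alpha)\le\eta_i+\epsilon,\qquad\text{and}\qquad
I^1_S(V_i,\alpha)\le\eta_i-c_0\ \text{ if $\alpha$ lifts to $Y_i$}.
\]
By Lemma~\ref{bezout}, a proportion $O_\epsilon(d^{-n})$ of the points lies in
$Z_\epsilon$.

Put $\lambda=D^{-\theta}$, so that $\lambda>1/d$. Average the three upper bounds
over $\alpha$, compare with \eqref{average}, and sum over $i$. We find that
\[
p_n\le C_\epsilon\lambda^n+C\sum_{k=0}^{n-1}\min(\epsilon,d^{-k})\,p_{n-1-k},
\]
where $C$ is independent of $\epsilon$. After increasing $C_\epsilon$, this
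holds for all $n\ge0$. Choose $\epsilon$ so small that
$C\sum_{k\ge0}\min(\epsilon,d^{-k})\lambda^{-k-1}\le1/2$. Induction then gives
$p_n\le2C_\epsilon\lambda^n$.
\end{proof}

\begin{defn}
A vertex $\alpha$ of the tree is \emph{$k$-generic} if the subgroup
$G_k(f,\alpha)$ of $\Aut(T_k)$ contains a conjugate of $\Gbar_k(f)$. A vertex is
\emph{regular} if it and all of its iterated preimages are $2$-generic.
\end{defn}

Both properties are Galois invariant, and regular vertices are stable. Applying
Proposition~\ref{hilbert} to $\mathcal C_k$ shows that all but
$O_k(D^{(1-\theta)n})$ points of $f^{-n}(\beta)$ are $k$-generic.

\begin{prop}\label{regular}
All but at most $CD^{(1-\theta)m}$ points of $f^{-m}(\beta)$ are regular.
\end{prop}

\begin{proof}
Suppose that $\gamma\in f^{-m}(\beta)$ is not regular. Let $i\ge0$ be least such
that some point of $f^{-i}(\gamma)$ is not $2$-generic. By minimality,
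$f^{-i}(\gamma)$ is a single orbit over $K(\gamma)$, so none of its $D^i$ points
is $2$-generic. The number of such $\gamma$ is therefore
$\ll\sum_{i\ge0}D^{(1-\theta)(m+i)-i}\ll D^{(1-\theta)m}$.
\end{proof}

Call a sequence $\alpha_n\in f^{-n}(\beta)$ \emph{thick} if
$[K(\alpha_n):K]\gg D^n$. Any sequence of preimages of a stable vertex is thick,
and thickness is preserved by finite extension of $K$.

\begin{lem}\label{thick}
Let $(\alpha_n)$ be thick.
\begin{enumerate}
\item[(i)] Every proper closed subset of $\P^N$ contains only finitely many
$\alpha_n$.
\item[(ii)] For each $k$, the point $\alpha_n$ is $k$-generic for all large $n$.
\item[(iii)] If $V$ is a geometric component of $f(\Crit f)$ defined over $K$,
and $S$ is large enough, then $I^1_S(V,\alpha_n)\to\hh_f(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
The conjugates of $\alpha_n$ make up a proportion of $f^{-n}(\beta)$ that is
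bounded below. So (i) follows from Lemma~\ref{bezout}, and (ii) from
Proposition~\ref{hilbert}. The numbers $I^1_S(V,\alpha)$ are bounded, and by
Lemma~\ref{siu} all but $o(D^n)$ of them are at most $\hh_f(V)+\epsilon$.
Together with \eqref{average}, this gives (iii).
\end{proof}

\section{Ramification and Galois theory}

We now show that two trees can carry the same Galois action only for a geometric
reason. We begin with a consequence of critical activity.

\begin{lem}\label{empty}
Let $f$ be critically active. Let $E_i$, for $i\in\Z/\ell\Z$, be reduced
effective divisors on $\P^N$. Suppose that $f(E_{i+1})\subseteq E_i$ and that
$E_{i+1}$ contains every noncritical component of $f^{-1}(E_i)$. Then every
$E_i$ is zero.
\end{lem}

\begin{proof}
Each component of $f^{-1}(E_i)$ is preperiodic, so it has canonical height zero
and is not critical. Hence $E_{i+1}=f^*E_i$, and $\deg E_i=d^\ell\deg E_i$.
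\end{proof}

\begin{prop}\label{isogeny}
Let $f_1,f_2$ be admissible of degree $d$, and suppose that
$\beta_i\in\P^N(\Kbar)$ is not postcritical for $f_i$. Let $\iota$ be an
isomorphism between their trees of preimages that commutes with an open subgroup
of $\Gal(\Kbar/K)$. Then $(\beta_1,\beta_2)$ lies on the graph of an
automorphism of $\P^N$, and this graph is periodic under $\Phi=(f_1,f_2)$.
\end{prop}

\begin{proof}
We freely replace $K$ by finite extensions. In particular, we may assume that
the $\beta_i$ are rational and that $\iota$ commutes with $\Gal(\Kbar/K)$. By
Proposition~\ref{regular}, the first tree has a thick infinite branch
$(\alpha_n)$. Put $a_n=(\alpha_n,\iota\alpha_n)$. Then
$K(a_n)=K(\alpha_n)=K(\iota\alpha_n)$, so $(\iota\alpha_n)$ is thick too.

The Zariski closure of $\{a_n:n\ge n_0\}$ is independent of $n_0$ for large
$n_0$. It is mapped onto itself by $\Phi$, so it contains $a_0$, and $\Phi$
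permutes its components. Let $Z_i$, for $i\in\Z/\ell\Z$, be a cycle of
components, with $\Phi(Z_{i+1})=Z_i$ and $a_0\in Z_0$. By Lemma~\ref{thick}(i),
each $Z_i$ maps onto both factors. The product of the degrees of the maps
$Z_{i+1}\to Z_i$ is $d^{\ell\dim Z_0}$.

Let $H_i\le\Aut(T_2)^2$ be the geometric monodromy group of the pair of covers
$f_1^2,f_2^2$ pulled back to $Z_i$. We may assume that it equals the arithmetic
monodromy group. Specialize at a point $a_n$ in the smooth locus of $Z_i$, with
$n$ large. By Lemma~\ref{thick}(ii), the group $H_i$ contains the diagonal, when
the two trees are identified by $\iota$. Therefore
$H_i=\{(u,v):uv^{-1}\in M_i\}$ for a normal subgroup $M_i$ of $\Aut(T_2)$.

Suppose first that some $M_i$ acts nontrivially on $T_1$. Then it is transitive
on the first level. Taking commutators with $S_D^D$ shows that it is transitive
on the second level as well. So $\Phi^{-2}(Z_i)$ is irreducible. Thus
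$Z_{i+1}=\Phi^{-1}(Z_i)$ and $\Phi^{-1}(Z_{i+1})$ is irreducible, which forces
$M_{i+1}$ to act nontrivially on $T_1$. Going around the cycle, all the degrees
equal $D^2$, and so $Z_0=\P^N\times\P^N$.

In this case, let $Y\to\P^N\times\P^N$ be a smooth projective model of the cover
that parametrizes bijections $f_1^{-1}(x_1)\to f_2^{-1}(x_2)$. It is
geometrically irreducible. Let $V$ be a component of $f_1(\Crit f_1)$. The
inertia group along $V\times\P^N$ acts nontrivially on the first fiber and
trivially on the second, so it fixes no bijection. Hence $m_1=0$ in
Lemma~\ref{siu}. But $\iota$ lifts a Zariski dense set of the $a_n$ to
$Y(K(\alpha_n))$. It follows that $\liminf I^1_S(V,\alpha_n)=0$, contrary to
Lemma~\ref{thick}(iii).

So every $M_i$ acts trivially on $T_1$. Then $\Phi^{-1}(Z_i)$ has two
components, of degrees $D$ and $D(D-1)$ over $Z_i$. Since $D-1$ is prime to $d$,
each $Z_{i+1}$ is the component of degree $D$. Hence $\dim Z_i=N$, and for
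$k=1,2$ the $k$th projection $Z_{i+1}\to\P^N$ is birationally the pullback by
$f_k$ of the $k$th projection $Z_i\to\P^N$. Lemma~\ref{empty} applies to the
branch divisors of the corresponding extensions of function fields. So these
extensions are unramified in codimension one, and are therefore trivial.

Thus $Z_i$ is the graph of a birational map $\sigma_i$, and
$f_2\sigma_{i+1}=\sigma_if_1$. A hypersurface is contracted by $\sigma_{i+1}$ if
and only if its image under $f_1$ is contracted by $\sigma_i$. By
Lemma~\ref{empty} again, no $\sigma_i$ contracts a hypersurface. The Jacobian
determinant of $\sigma_i$ therefore vanishes on no hypersurface, so $\sigma_i$
is linear.
\end{proof}

\section{Proof of Main Theorems}

We treat several trees at once, as in the multitree formulation of \cite{BDGHT}.

\begin{prop}\label{final}
Let $f_1,\dots,f_s$ be admissible endomorphisms of $\P^N$ of degree $d$. Suppose
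that $\beta_i\in\P^N(K)$ is not periodic, postcritical, or symmetric for $f_i$,
and that no two of the pairs $(f_i,\beta_i)$ are related. Then
\[
\lim_{n\to\infty}D^{-n}\log\Big[\prod_{i=1}^sK_n(f_i,\beta_i):K\Big]
=\sum_{i=1}^s\kappa(f_i).
\]
\end{prop}

\begin{proof}
The upper bound follows from \eqref{special}. For the lower bound, fix $m$, and
let $R_i$ be the set of regular points of $f_i^{-m}(\beta_i)$. Let $L$ be the
field generated by all the $R_i$, and put $\mathcal G=\Gal(\Kbar/L)$. Consider
the disjoint union of the trees above the points of the $R_i$, with levels
counted from these roots. Let $H_n$ be the group induced by $\mathcal G$ on
level $n$ of this forest.

For $\gamma\in R_i$, every $G_n(f_i,\gamma)$ is large by Lemma~\ref{local}, and
$\mathcal G$ has open image in $G_\infty(f_i,\gamma)$. So there is $n_0$ such
that, for each $n\ge n_0$, the group induced by $\mathcal G$ on level $n+1$ of
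the tree above $\gamma$ contains $A_D^{D^n}$. This has two consequences.
\begin{itemize}
\item A $\mathcal G$-orbit $O$ of level $n\ge n_0$ gives a chief factor $A_D^O$
of $H_{n'}$ for every $n'>n$.
\item An orbit of level $n>n_0$ is a union of sets of siblings, and these sets
are its minimal blocks with more than one element.
\end{itemize}

We claim that only finitely many pairs of distinct orbits are isomorphic as
$\mathcal G$-sets. By the second point, an isomorphism between two orbits of
levels greater than $n_0$ descends to their orbits of parents, which are again
distinct. Continue until one of the two has level at most $n_0$. The other then
has bounded size, and hence bounded level. If the claim failed, K\"onig's lemma
would give an equivariant isomorphism between the infinite forests above two
distinct orbits. Restrict it to the tree above one vertex and apply
Proposition~\ref{isogeny}. We obtain a map $\sigma$ carrying that vertex to a
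different vertex. The two vertices belong to the same pair $(f_i,\beta_i)$,
since different pairs are unrelated. Then $\sigma=1$, since $\beta_i$ is not
symmetric. So one point occurs at two different levels, and $\beta_i$ is
periodic. This contradiction proves the claim.

Hence, apart from finitely many, the chief factors $A_D^O$ are pairwise
nonisomorphic as $\mathcal G$-groups. By the Jordan--H\"older theorem, the
number
\begin{equation}\label{defect}
\#\{\text{vertices of level}<n\}
-\#\{\text{composition factors $A_D$ of }H_n\}
\end{equation}
is bounded. It is nondecreasing in $n$, so it is eventually constant.

Fix $k$ and let $n$ be large. The kernel $M$ of $H_{n+k}\to H_n$ is a subgroup
of $\prod_\alpha\Aut(T_k)$, where $\alpha$ runs over level $n$. It has the
greatest possible number of composition factors $A_D$. So its projections
$M_\alpha$ are large, and Lemma~\ref{product} gives
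$M\supseteq\prod M_\alpha^\perf$.

Let $\alpha$ lie above $R_i$. The group $M_\alpha$ is normal in
$\Gal(L(f_i^{-k}(\alpha))/L(\alpha))$. By Lemma~\ref{thick}(ii) over $L$, the
latter group contains a conjugate of $\Gbar_k(f_i)$ once $n$ is large. So
$M_\alpha^\perf$ contains a conjugate of
$\Gbar_k(f_i)^\perf=G_k(f_i)^\perf$. Lemma~\ref{signs} now gives
\[
\log|H_{n+k}|\ge\sum_i|R_i|\,D^n\big(\log|G_k(f_i)|-(D-2)^k\big).
\]
The compositum of the fields $K_{m+n+k}(f_i,\beta_i)$ has degree at least
$|H_{n+k}|$. Divide by $D^{m+n+k}$, and let $n$, $k$ and $m$ tend to infinity in
this order. Since $|R_i|/D^m\to1$ by Proposition~\ref{regular}, the lower bound
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
The first assertion follows from Proposition~\ref{regular}. If $D^{\theta n}>C$,
then some point of $f^{-n}(\beta)$ is stable. If moreover $f^{-n}(\beta)$ is a
single orbit, then all of its points are stable, and so is $\beta$.
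\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The equivalence follows from Proposition~\ref{necessary} and from
Proposition~\ref{final} with $s=1$.

Suppose that (1) holds and that $\beta$ is eventually stable. Orbits split at
only finitely many levels, so every Galois orbit in $f^{-m}(\beta)$ has
$\gg D^m$ points. By Proposition~\ref{regular}, all points of $f^{-m}(\beta)$
are regular when $m$ is large. For such an $m$, the boundedness of
\eqref{defect} shows that $G_n(f,\beta)$ has all but a bounded number of the
composition factors $A_D$ of $\Aut(T_n)$. The remaining composition factors of
$\Aut(T_n)$ have order $2$, so the odd part of the index is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disjoint}]
Part (a) follows from Proposition~\ref{isogeny}. For Galois extensions, the
degree of the intersection is the product of the degrees divided by the degree
of the compositum. So (b) follows from \eqref{special} and
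Proposition~\ref{final} with $s=2$.
\end{proof}

\section{The general endomorphism}

It remains to show that admissible maps are plentiful.

\begin{proof}[Proof of Proposition~\ref{general}]
Consider the following conditions on an endomorphism $f$:
\begin{enumerate}
\item[(a)] The critical divisor is smooth in codimension one.
\item[(b)] Some point has exactly $D-1$ preimages under $f$.
\item[(c)] Some point has $D$ preimages under $f$ and exactly $D^2-1$ under
$f^2$.
\end{enumerate}
They are constructible and persist under small perturbations, so they are
Zariski open. Condition (a) makes $\Crit f$ irreducible. Together with (b), it
shows that the transitive group $\Gbar_1(f)$ is generated by transpositions, and
so equals $S_D$. Condition (c) then supplies a transposition of two siblings on
the second level, and $\Gbar_2(f)=\Aut(T_2)$.

We check that each condition is satisfied somewhere. For $\bx\ne0$, the linear
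map $\bff\mapsto d\bff(\bx)$ is onto the space of matrices. By generic
smoothness, for general $\bff$ the map $\bx\mapsto d\bff(\bx)$ is transverse to
the stratification by rank. The matrices of corank at least $2$ have codimension
$4$, so (a) holds.

For (b), let $N-1$ forms of degree $d$ cut out a smooth curve. For the next
form, take the product of a general tangent hyperplane and $d-1$ general
hyperplanes. These $N$ forms have exactly $D-1$ common zeros, and one more
general form completes them to an endomorphism $g$.

For (c), let $v$ have $D-1$ preimages under $g$, and let $x$ lie in a fiber of
$g$ with $D$ points. A general $\sigma\in\PGL_{N+1}$ with $\sigma(v)=x$ moves
the branch locus of $g$ off the other points of this fiber. Then $f=\sigma g$
satisfies (c) at the point $f(x)$.

Finally we use two known results. First, a one-parameter family has
$\hh_f(\Crit f)>0$ if and only if its bifurcation locus is nonempty; see
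\cite[Theorem B]{GV} and \cite[Section 1]{GTV}. Second, a non-isotrivial
one-parameter family passing through a general point of the moduli space has
nonempty bifurcation locus \cite[Proposition 1.7]{JX}; see also
\cite[Theorem A]{GTV}. Let $U$ be the open set on which (a), (b), (c) and this
last genericity condition hold. If $f\in U(K)$ is non-isotrivial, then
$\Crit f$ is irreducible and has positive canonical height. Since
$(N,d)\ne(2,2)$, we have $D\ge5$, and $f$ is admissible.
\end{proof}

\end{document}
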